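\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}\def\ZZ{\mathbb{Z}}
\def\Aen{\mathfrak{A}}\def\aen{\mathfrak{a}}\def\den{\mathfrak{d}}
\def\men{\mathfrak{m}}\def\ren{\mathfrak{r}}
\def\Ic{\mathcal{I}}\def\Lc{\mathcal{L}}\def\Oc{\mathcal{O}}
\def\Sc{\mathcal{S}}\def\Xc{\mathcal{X}}
\def\Hb{\mathbf{H}}\def\Tb{\mathbf{T}}\def\Sh{\mathbf{Sh}}\def\wb{\mathbf{w}}
\def\eps{\varepsilon}\def\qcom{{\mathrm{qcom}}}\def\half{\tfrac12}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}\DeclareMathOperator{\pd}{pd}
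\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{The Hall algebra of a curve: ramification and syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

Fix a smooth projective geometrically connected curve $X$ of genus $g$ over
$\FF_q$. The finitely supported complex functions on the set of vector bundles
on $X$ form the {\em Hall algebra} $H$. It is generated by cusp forms and graded
by the number $n$ of cusp forms in a product, which we call the {\em weight}.
The main theorem of Kapranov, Schiffmann and Vasserot \cite[\S3.4]{KSV}
identifies $H$ with a shuffle algebra built from Rankin--Selberg L-functions.
That algebra is defined as the span of the products of functions of one
variable. Their theorem therefore does not say which symmetric functions occur
or what the relations are. It also concerns unramified forms only.

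\vskip .2cm

The functional equations of Eisenstein series give relations of weight 2
\cite{K}. For an elliptic curve one must add relations of weight 3 and no
others, by Schiffmann \cite{S} and Fratila \cite{F}. Cubic relations were tied
to zeroes of zeta functions, by means of the bar complex, in \cite{KSV2}. In
arbitrary genus, Negu\c t \cite{N} described the spherical subalgebra of
\cite{SV} by wheel conditions in three variables. The work closest to ours is
that of Negu\c t, Sala and Schiffmann \cite{NSS}. They present, by quadratic and
cubic relations, the subalgebra of $H$ generated by the absolutely cuspidal
eigenforms.

\vskip .2cm

We strengthen the theorem of \cite{KSV} in two directions. First, we allow
{\em arbitrary ramification}. Let $\Hb$ be the Hall algebra of all compactly
supported smooth automorphic functions on the groups $GL_r$ over $\FF_q(X)$.
Theorem \ref{thm:main} identifies $\Hb$ with an explicit space of symmetric
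sections, cut out by one condition in two variables and one in three.
Theorem \ref{thm:cubic} says that all relations of $\Hb$ follow from those of
weights 2 and 3. Nothing is assumed about the curve, the level or the cusp forms.

\vskip .2cm

Second, we go beyond relations to {\em all higher syzygies}.
Theorem \ref{thm:duality} says that, at every level, the bar homology of $\Hb$ is
dual to the local cohomology of $\Hb$ as a Hecke module. For the algebra $H$ we
deduce in Theorem \ref{thm:syz} that
$$\Tor_i^H(\CC,\CC)\quad\text{is concentrated in the weights}\quad
i\leqslant n\leqslant \frac{i(i+1)}2,$$
and that the upper bound is attained for every $i$ and every curve of positive
genus. The case $i=1$ is generation by cusp forms, and the case $i=2$ is the
cubic presentation. For the ramified algebra and $i\geqslant3$ we prove the
duality but no such bound.

\vskip .2cm

Several ideas are borrowed. Filtering a shuffle algebra by specializations is
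the method of \cite{FHHSY}. The bundle in which our sections take values is an
adelic version of the families of Emerton and Helm \cite{EH}. The proof of
Theorem \ref{thm:duality} adapts an argument of Bernstein, Bezrukavnikov and
Kazhdan \cite{BBK} for $p$-adic groups; related global dualities appear in
\cite{DW,C}. The link between Hall algebras of curves and commuting varieties
comes from \cite{SV}, and the geometric derivation of wheel conditions from Zhao
\cite{Zh}; see also \cite{G}.

\vskip .2cm

Section 1 contains the local representation theory. Section 2 defines $\Hb$ and
its bar complex and applies reduction theory to the latter. Section 3 constructs
the shuffle algebra, and the theorems are stated in \S\ref{sec:main}. Their
proofs occupy Sections 4, 5 and 6.

\section{Generalities on Speh representations.}

In this section we consider smooth complex representations of the groups
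$GL_r(F)$, for a non-archimedean local field $F$. We write $\nu=|\det|$, and
$\times$ for normalized induction from block upper triangular subgroups.

\subsection{Segments.}
Let $\tau$ be irreducible, with $\tau\nu^{-e}$ tempered for some real number
$e=e(\tau)$. We call $\Delta=(\tau,\tau\nu,\dots,\tau\nu^{m-1})$ a {\em segment}
of length $|\Delta|=m$. It {\em starts} at $a(\Delta)=e$ and {\em ends} at
$b(\Delta)=e+m-1$. By the Langlands classification,
$\tau\times\cdots\times\tau\nu^{m-1}$ has a unique irreducible submodule, the
{\em Speh representation} $\Sp(\Delta)$. Write $\Delta\ll\Delta'$ if
$a(\Delta)+1\leqslant a(\Delta')$ and $b(\Delta)+1\leqslant b(\Delta')$.

\begin{prop}\label{prop:irr}
The product $\Sp(\Delta)\times\Sp(\Delta')$ is irreducible unless
$\Delta\ll\Delta'$ or $\Delta'\ll\Delta$.
\end{prop}

\begin{proof}
Suppose that $\tau$ is essentially square integrable, with cuspidal support
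$\rho\nu^{e-t},\dots,\rho\nu^{e+t}$ and $\rho$ unitary. Call $a(\Delta)\pm t$ and
$b(\Delta)\pm t$ the corners of $\Sp(\Delta)$. A product of such Speh
representations is irreducible unless, for some two factors, each corner of one
exceeds the corresponding corner of the other by a positive integer
(\cite{T2}; see also \cite[I.6.3, I.9]{MW1}). Averaging the corners shows that
two such factors are related by $\ll$.

In general $\tau=\delta_1\times\cdots\times\delta_k$, with $\delta_i$ essentially
square integrable and $e(\delta_i)=e(\tau)$. The product of the
$\Sp(\delta_i,\dots,\delta_i\nu^{m-1})$ is irreducible by this criterion, so it
equals $\Sp(\Delta)$. Now apply the criterion again.
\end{proof}

\subsection{Derivatives.}
If $\sigma$ has central character $\omega$, define $\eps(\sigma)$ by
$|\omega|=|\cdot|^{\eps(\sigma)}$. This number is additive for $\times$. Let $P$
be the mirabolic subgroup and $L$ the hyperplane that it preserves. The
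Bernstein--Zelevinsky derivatives $\sigma^{(k)}$, $k\geqslant1$, are exact
functors on $P$-modules. We use the following facts.

\begin{itemize}
\item[(D1)] View $\sigma\times\sigma'$ as a space of sections on a Grassmannian.
Restriction to the subspaces of $L$ is a surjection of $P$-modules
$\sigma\times\sigma'\to\sigma\times(\sigma'|_P)$. The $k$th derivative of its
target is $\sigma\times\sigma'^{(k)}$. That of its kernel is glued from the
$\sigma^{(i)}\times\sigma'^{(k-i)}$ with $i\geqslant1$ \cite[4.13, 4.14]{BZ}.

\item[(D2)] Let $\sigma$ be irreducible, with Zelevinsky parameter
$\{[\rho_j\nu^{a_j},\rho_j\nu^{b_j}]\}$, where $\rho_j$ is a unitary cuspidal
representation of $GL_{d_j}(F)$. Its highest derivative has order $k=\sum d_j$
and is the irreducible representation obtained by lowering each $b_j$ by 1.
Every nonzero $P$-submodule of $\sigma$ has nonzero $k$th derivative. The
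parameter of $\sigma^\vee$ is $\{[\rho_j^\vee\nu^{-b_j},\rho_j^\vee\nu^{-a_j}]\}$
\cite[6.8, 7.10, 8.1]{Z}.

\item[(D3)] Let $\tau$ be tempered. The constituents of $\tau^{(i)}$ have
$\eps\geqslant0$ \cite[9.6]{Z}. The highest derivative of
$\Sp(\tau\nu,\tau\nu^2)$ is $\tau\nu$. This follows from (D2) and the Zelevinsky
parameter of a Speh representation \cite{T1}, \cite[\S2]{LMao}.
\end{itemize}

\subsection{The Speh representation as an intersection.}
For square integrable $\tau$, the next statement is dual to a case of the theorem
of Lapid and M\'inguez \cite{LM} on ladders. We need it for all tempered $\tau$.

\begin{prop}\label{prop:inter}
Let $\tau$ be a tempered representation of $GL_r(F)$ and put $\tau_j=\tau\nu^j$.
Inside $\tau_1\times\cdots\times\tau_m$ we have
$$\Sp(\tau_1,\dots,\tau_m)=\bigcap_{j=1}^{m-1}
\tau_1\times\cdots\times\Sp(\tau_j,\tau_{j+1})\times\cdots\times\tau_m.$$
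\end{prop}

\begin{proof}
The intersection $Y_m$ contains the socle $\Sp(\tau_1,\dots,\tau_m)$. We prove by
induction on $m$ that it is irreducible, the cases $m\leqslant2$ being clear.

First, a section in $\Sp(\tau_1,\tau_2)$ which vanishes on the subspaces of a
hyperplane is zero. We may assume that the hyperplane is $L$. If the $P$-module
of such sections were nonzero, its $r$th derivative would be $\tau_1$, by (D2)
and (D3). By (D1), $\tau_1$ would occur in
$\tau_1^{(i)}\times\tau_2^{(r-i)}$ for some $i\geqslant1$. But the constituents of
this product have $\eps\geqslant(r-i)+2i>r=\eps(\tau_1)$.

Now view $f\in Y_m$ as a section on the variety of flags
$0=V_0\subset V_1\subset\cdots\subset V_m=F^{rm}$ with $\dim V_j=jr$. Suppose that
$f$ vanishes whenever $V_j\subset L$, for some $1\leqslant j<m$. Take a flag with
$V_{j-1}\subset L$ and $V_j\not\subset L$, and let $V_j$ vary. The previous
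paragraph, applied to the hyperplane $(L\cap V_{j+1})/V_{j-1}$, shows that $f$
vanishes at this flag. By descending induction on $j$, the map of (D1) embeds
$Y_m\subset Y_{m-1}\times\tau_m$ into $Y_{m-1}\times(\tau_m|_P)$. Hence
\begin{equation}\label{eq:der}
Y_m^{(k)}\subset Y_{m-1}\times\tau_m^{(k)},\qquad k\geqslant1.
\end{equation}

Let $\sigma$ be a constituent of $Y_m$, with $a_j,b_j,d_j,k$ as in (D2). By
\eqref{eq:der} and (D3) we have $k\leqslant r$ and
$$\textstyle\sum d_jb_j=\eps(\sigma)-\eps(\sigma^{(k)})\leqslant rm-(r-k)m=km.$$
The outer automorphism of $GL_{rm}$ that preserves the upper triangular subgroup,
followed by the twist by $\nu^{m+1}$, takes $Y_m$ to its analogue for
$\tau^\vee$. It takes $\sigma$ to $\sigma^\vee\nu^{m+1}$. So we also have
$\sum d_j(m+1-a_j)\leqslant km$. Adding the two inequalities gives
$rm=\sum d_j(b_j-a_j+1)\leqslant km$. Thus $k=r$ for every constituent. Since
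$Y_m^{(r)}$ embeds in the irreducible module $Y_{m-1}$, there is only one
constituent.
\end{proof}

\section{The ramified Hall algebra of a curve.}

\subsection{The algebra and its bar complex.}
Let $K=\FF_q(X)$, let $\widehat\Oc\subset\Aen$ be the rings of integral ad\`eles
and of ad\`eles, and put $G_r=GL_r(\Aen)$. We use $\nu$ and $\times$ for these
groups too. Set
$$\Hb=\bigoplus_{r\geqslant0}\Hb^{(r)},\qquad
\Hb^{(r)}=C_c^\infty(GL_r(K)\backslash G_r).$$
For the standard parabolic subgroup $P=M_PN_P$ of type $(r_1,\dots,r_k)$ we have
\begin{equation}\label{eq:BP}
\Hb^{(r_1)}\times\cdots\times\Hb^{(r_k)}
=C_c^\infty(N_P(\Aen)M_P(K)\backslash G_r).
\end{equation}
Summation over $P(K)\backslash GL_r(K)$ makes $\Hb$ an associative algebra with
respect to $\times$. The $GL_r(\widehat\Oc)$-invariants, for all $r$, form an
ordinary algebra. It is the algebra $H$ of \cite{KSV}, after each $H^{(r)}$ is
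rescaled to remove the constant $q^{(1-g)r_1r_2/2}$ from the product.

The {\em bar complex} of $\Hb$ has in degree $k$ the sum of the spaces
\eqref{eq:BP} with $k$ nonzero blocks. Its differential is the alternating sum of
the products of adjacent blocks. Its $GL_r(\widehat\Oc)$-invariants compute
$\Tor^H(\CC,\CC)$.

Fix $r$ and the principal congruence subgroup $U\subset G_r$ of an effective
divisor $\den$. Let $B$ be the $U$-invariant part of the bar complex in rank $r$.
It consists of the finitely supported functions on the sets
$$\Xc_P=N_P(\Aen)M_P(K)\backslash G_r/U.$$
Invariant measures identify its linear dual with $C=\bigoplus_PC_P$, where $C_P$
is the space of all functions on $\Xc_P$.

\subsection{Truncation.}
An element $\gamma\in G_r$ defines a vector bundle $E$, with lattices
$\gamma_x\widehat\Oc_x^{\,r}$, and $P$ defines a flag of subbundles in $E$. The
graded pieces $E_1,\dots,E_k$, where $E_1$ is a subbundle, depend only on the
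class $\xi\in\Xc_P$ of $\gamma$. Concatenate their Harder--Narasimhan polygons and
subtract the linear function $j\deg(E)/r$. This gives numbers $h_j(\xi)$,
$0\leqslant j\leqslant r$, with $h_0=h_r=0$.

Let $C^\kappa\subset C$ consist of the functions supported where
$h_j\leqslant\kappa j(r-j)$ for all $j$, and put
$C^b=\bigcup_\kappa C^\kappa=\bigoplus_PC_P^b$. A Hecke modification changes $h$
by a bounded amount, so $C^b$ is stable under Hecke operators.

\begin{lemma}\label{lem:trunc}
The inclusion $C^b\subset C$ is a quasi-isomorphism of complexes.
\end{lemma}

\begin{proof}
Let $2\kappa>\max(0,2g-2+\deg\den)$. Let $\eta(\xi)$ be the maximum of
$h_j(\xi)-\kappa j(r-j)$, and $j(\xi)$ the least index attaining it. The polygon of
an extension lies on or above the concatenation of the polygons of its two
pieces. So the differential does not decrease $\eta$, and when it preserves
$\eta$ it does not increase $j(\xi)$. In particular the points with $\eta>0$ span
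a subcomplex $B'$, whose annihilator is $C^\kappa$. It suffices to show that $B'$
is acyclic.

Impose an upper bound on $\max_a\mu_{\max}(E_a)-\deg(E)/r$. This defines a
subcomplex of $B'$ on which $h$ takes finitely many values, and such subcomplexes
exhaust $B'$. Filter one of them by $(\eta,j(\xi))$ and consider a graded piece,
with $j(\xi)=j$. By maximality its points satisfy
$2h_j-h_{j-1}-h_{j+1}\geqslant2\kappa$.

If $j$ separates the blocks $E_a$ and $E_{a+1}$, this says that
$\mu_{\min}(E_a)-\mu_{\max}(E_{a+1})\geqslant2\kappa$. Hence
$H^1(X,E_{a+1}^\vee\otimes E_a(-\den))=0$. The product of these two blocks is then
supported at a single point, the split extension with its level structure, and
this point has the same $h$. Conversely, a point for which $j$ lies inside a block
arises in exactly one such way, by cutting the Harder--Narasimhan filtration at
$j$. So the graded piece is the cone of an isomorphism.
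\end{proof}

For $x\notin\den$ let $T_{x,j}$ be the Hecke operator which sums a function over
the subsheaves $E'\subset E$ with $E/E'\simeq\Oc_x^{\oplus j}$. Here $\Oc_x$ is the
skyscraper sheaf at $x$.

\begin{lemma}\label{lem:invert}
If $P$ is proper, with first block of size $r_1$, then $T_{x,r_1}-c$ is bijective
on $C_P^b$ for every $c\in\CC$.
\end{lemma}

\begin{proof}
A modification has $E_a/E'_a\simeq\Oc_x^{\oplus j_a}$ with $\sum j_a=r_1$. Those
with $j_1=r_1$ all give the same point of $\Xc_P$, obtained by replacing $E_1$ with
$E_1(-x)$. Their contribution $Z$ is a nonzero multiple of a translation, hence
bijective on $C_P^b$. Write $T_{x,r_1}-c=Z(1+Z')$.

The value $(Z'\phi)(\xi)$ is a linear combination of values $\phi(\xi')$. Here
$\xi'$ is either $(E_1(x),E_2,\dots,E_k)$ or a modification of it with $j_1<r_1$.
In the first case $h_j$ increases by $\deg(x)(\min(j,r_1)-jr_1/r)$. In the second
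case $\xi'$ and $\xi$ have the same total degree, and the new first piece strictly
contains $E_1$. On the $a$th block, for $a\geqslant2$, the polygon rises by at
least $\deg(x)(r_1-j_1-\dots-j_a)\geqslant0$. In both cases
$$h(\xi')\geqslant h(\xi),\qquad h_{r_1}(\xi')\geqslant h_{r_1}(\xi)+1/r.$$
So $Z'$ preserves each $C^\kappa\cap C_P$, and on this space the series
$\sum_l(-Z')^l\phi$ is a finite sum at every point. It inverts $1+Z'$.
\end{proof}

\section{The spectral picture}

\subsection{The scheme of cuspidal representations.}
Let $\Sigma$ be the set of all cuspidal automorphic representations of the groups
$G_r$, ramified or not, unitary or not. Each orbit $\{\pi\nu^s\}$ is a copy of
$\GG_m$, and $\Sigma$ is the disjoint union of these curves. Let $e(\pi)$ be the
real number such that $\pi\nu^{-e(\pi)}$ is unitary. The local components of
$\pi\nu^{-e(\pi)}$ are tempered \cite[VI.10]{L}. We therefore have segments in
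$\Sigma$ and representations $\Sp(\Delta)=\bigotimes'_x\Sp(\Delta_x)$.
Propositions \ref{prop:irr} and \ref{prop:inter} hold for them, place by place.

Let $\Ic$ be the bundle on $\Sigma^n$ with fiber $\pi_1\times\cdots\times\pi_n$.
For fixed total rank $r$ and level $U$, its invariants form a vector bundle of
finite rank, which is zero on all but finitely many components. Statements about
bundles and modules refer to these invariants, for every $r$ and $U$. We write
$\Gamma_\qcom$ for regular sections supported on finitely many components.

Fourier transform in the degree and multiplicity one identify the space $\Hb_1$
of cuspidal functions with $\Gamma_\qcom(\Sigma,\Ic)$. Thus multiplication gives
maps
$$\mu_n:\ \Hb_1^{\times n}=\Gamma_\qcom(\Sigma^n,\Ic)\longrightarrow\Hb,$$
whose images we denote by $\Hb_n$. The standard intertwiners
$M_{\pi,\pi'}:\pi\times\pi'\to\pi'\times\pi$ define an action $w\mapsto M_w$ of
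$S_n$ on the rational sections of $\Ic$ \cite[IV.1]{MW2}. The next statement is
classical in substance. Its unramified case is the shuffle realization of
\cite{KSV}.

\begin{prop}\label{prop:classical}
We have $\Hb=\bigoplus_n\Hb_n$, and $\ker\mu_n$ is the kernel of
$\sum_{w\in S_n}M_w$.
\end{prop}

\begin{proof}
Fix $r$, $U$ and the degree. Among all functions, the annihilator of the products
of elements of smaller rank is the space of cuspidal functions. This space is
finite dimensional and consists of finitely supported functions
\cite[I.2.9]{MW2}. By positivity of the scalar product it is a complement to the
span of the products. Induction on $r$ gives $\Hb=\sum\Hb_n$.

The functions $\mu_n(\phi)$ are pseudo-Eisenstein series. By the scalar product
formula \cite[II.2.1]{MW2}, they are orthogonal for different $n$. For equal $n$,
the product $(\mu_n\phi,\mu_n\phi')$ is the integral of the pairing of
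$\sum M_w\phi$ with $\phi'$ over a compact torus in each component. Since $\phi'$
is arbitrary, positivity gives the claim.
\end{proof}

\subsection{L-functions and normalized intertwiners.}
Using complete Rankin--Selberg L-functions, put
$\Lambda(\pi,\pi')=L(1,\pi^\vee\times\pi')$. This is a rational function on
$\Sigma^2$, invariant under simultaneous twists. By
\cite[VI.10 and Appendice B]{L} it has the following properties.
\begin{itemize}
\item[(L1)] Its poles are the divisors $\pi=\pi'$ and $\pi=\pi'\nu$, and they are
simple.
\item[(L2)] The ratio $\Lambda(\pi'\nu,\pi)/\Lambda(\pi,\pi')$ is regular and
invertible.
\item[(L3)] Its zeroes satisfy $e(\pi)=e(\pi')+\half$.
\end{itemize}
Let $z(\pi,\pi')\geqslant0$ be the multiplicity at $(\pi,\pi')$ of its divisor of
zeroes. Define $N$ by
$$M_{\pi,\pi'}=\frac{\Lambda(\pi,\pi')}{\Lambda(\pi',\pi)}\,N_{\pi,\pi'}.$$
This gives a second rational action $w\mapsto N_w$ of $S_n$. By the functional
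equation, $N$ is the tensor product of the local intertwiners in Langlands'
normalization. Temperedness and \cite[I.1, I.2]{MW1} give the first two of the
following properties.
\begin{itemize}
\item[(N1)] $N_{\pi,\pi'}$ is regular if $e(\pi)\geqslant e(\pi')$.
\item[(N2)] If $e(\pi_1)\geqslant\dots\geqslant e(\pi_n)$, the operator that
reverses the order is nonzero, and its image is the Langlands quotient. For a
segment this image is $\Sp(\Delta)$.
\item[(N3)] $N_{\pi,\pi}=1$.
\end{itemize}
We recall the reason for (N3). As $\pi\times\pi$ is irreducible, $N_{\pi,\pi}$ is
a scalar, and $M_{\pi,\pi}=-N_{\pi,\pi}$ by (L1). For a large finite set $S$ of
places, the Whittaker coefficient of the Eisenstein series of
$\phi\in\pi\nu^s\times\pi\nu^{-s}$ is $W_s(\phi)/L^S(1+2s,\pi\times\pi^\vee)$,
where $W_s$ is entire and $W_0\neq0$ \cite{Sha,Lo}. The denominator has a simple
pole at $s=0$. So the functional equation of the Eisenstein series gives
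$W_0\circ M_{\pi,\pi}=-W_0$.

\subsection{The shuffle algebra.}
Inside the sheaf of rational sections of $\Ic$ put
$$\Lc=\sum_{w\in S_n}N_w(\Ic).$$
By (N1) we have $\Lc=\Ic$ near any point with
$e(\pi_1)\leqslant\dots\leqslant e(\pi_n)$. Thus $\Lc$ is an $S_n$-equivariant
vector bundle. Its fiber at any point is the product of the $\pi_\alpha$ in the
order of increasing $e$. By (N3), the transposition $(\alpha\,\beta)$ acts
trivially on $\Lc$ over the diagonal $\pi_\alpha=\pi_\beta$.

If $t$ is the coordinate on a component of $\Sigma$, the twist by $\nu$ multiplies
$t$ by a constant $c$. Put $f=(1-ct/t')(1-ct'/t)$ on the square of this
component, and $f=1$ on products of distinct components. The function
$\lambda=f\Lambda$ has a simple pole on the diagonal and no other pole. Its zeroes
are those of $\Lambda$, together with a simple zero along $\pi'=\pi\nu$. Define
\begin{equation}\label{eq:Phi}
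\Phi(\mu_n\phi)=\sum_{w\in S_n}N_w\Bigl(\phi\prod_{\alpha<\beta}
\lambda(\pi_\alpha,\pi_\beta)\Bigr)
=\prod_{\alpha<\beta}\lambda(\pi_\alpha,\pi_\beta)\cdot\sum_{w\in S_n}M_w\phi.
\end{equation}
By Proposition \ref{prop:classical}, $\Phi$ is well defined and injective. An
invariant section of $\Lc$ cannot have a simple pole along a diagonal, so $\Phi$
takes values in $\Gamma_\qcom(\Sigma^n,\Lc)^{S_n}$. It transforms the
multiplication $\Hb_n\times\Hb_m\to\Hb_{n+m}$ into the {\em shuffle product}
$$F\longmapsto\frac1{n!\,m!}\sum_{w\in S_{n+m}}N_w\Bigl(F
\prod_{\alpha\leqslant n<\beta}\lambda(\pi_\alpha,\pi_\beta)\Bigr).$$

\begin{df}
Let $D\subset\Sigma^n$ be the divisor $\pi_2=\pi_1\nu$. Let $\Sh_n$ be the space
of sections $F\in\Gamma_\qcom(\Sigma^n,\Lc)^{S_n}$ which satisfy the following
conditions.
\begin{itemize}
\item[{\rm(S)}] The Speh condition, for $n\geqslant2$: at the points of $D$ with
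$e(\pi_1)\leqslant\dots\leqslant e(\pi_n)$, the value of $F$ lies in
$\Sp(\pi_1,\pi_2)\times\pi_3\times\cdots\times\pi_n$.
\item[{\rm(W)}] The wheel condition, for $n\geqslant3$: the section $F|_D$
vanishes, with multiplicities, on the divisor $D'\subset D$ of zeroes of
$\Lambda(\pi_3,\pi_1)$.
\end{itemize}
\end{df}

The points in (S) are Zariski dense in $D$, so (S) is a condition at the generic
points of $D$.

\subsection{The main theorems.}\label{sec:main}

\begin{thm}\label{thm:main}
The map $\Phi$ is an isomorphism of algebras from $\Hb$ onto $\bigoplus_n\Sh_n$,
equipped with the shuffle product. It commutes with the groups $GL_r(\Aen)$.
\end{thm}

On $GL_r(\widehat\Oc)$-invariants the operators $N_w$ are regular and invertible.
So $\Lc=\Ic$ is a line bundle on the unramified components, and (S) is automatic.
Thus (W) alone cuts out the algebra $H$ of \cite{KSV}.

Let $\Tb_{i,n}$ be the weight $n$ part of the $i$th homology of the bar complex of
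$\Hb$. The weight $n$ part of this complex consists of quotients of copies of
$\Gamma_\qcom(\Sigma^n,\Ic)$, and Proposition \ref{prop:classical} shows that
symmetric functions act on it. So $\Tb_{i,n}^U$ and $\Hb_n^U$ are coherent
modules on the smooth scheme $\Sym^n(\Sigma)$. For a point $d$ of this scheme,
$d^\vee$ denotes its contragredient and $H^i_d$ denotes local cohomology. The
Matlis dual of a module at $d$ is the space of linear forms on it that are killed
by a power of the maximal ideal of $d$.

\begin{thm}\label{thm:duality}
For every level $U$ and every $d\in\Sym^n(\Sigma)$, the Matlis dual of
$\Tb_{i,n}^U$ at $d$ is isomorphic to $H^i_{d^\vee}(\Hb_n^U)$.
\end{thm}

\begin{thm}\label{thm:cubic}
The ideal of relations $\bigoplus_n\ker\mu_n$ in the tensor algebra
$\bigoplus_n\Hb_1^{\times n}$ is generated in weights 2 and 3. The module
$\Tb_{2,3}$ of new cubic relations is supported exactly at the points
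$\pi+\pi\nu+\pi'$ with $\Lambda(\pi',\pi)=0$.
\end{thm}

\begin{thm}\label{thm:syz}
Let $H$ be the Hall algebra of vector bundles on $X$, and let $i\geqslant1$.

(a) The weight $n$ part of $\Tor_i^H(\CC,\CC)$ vanishes unless
$i\leqslant n\leqslant i(i+1)/2$.

(b) If $g\geqslant1$, it is nonzero for $n=i(i+1)/2$.
\end{thm}

\subsection{Example: spherical Hall algebras.}
The bar complex of $H$ splits according to the components of $\Sym^n(\Sigma)$. The
summand in which all variables are characters $\nu^s$ of $G_1$ is the bar complex
of the spherical subalgebra. The classes constructed in \S\ref{sec:stair} lie in
this summand, so both parts of Theorem \ref{thm:syz} hold for the spherical
subalgebra as well. For instance, the successive terms of the minimal resolution
of $\CC$ over the vector bundle part of the elliptic Hall algebra have generators
of top weights $1,3,6,10,\dots$. For $g=0$ the condition (W) is empty, so $H$ is
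locally free, and Theorem \ref{thm:duality} leaves only the weight $n=i$.

\section{Specialization to segments and the proof of Theorem \ref{thm:main}.}
\label{sec:special}

\subsection{The conditions are necessary.}
A {\em word} $\wb$ is an ordering of the {\em letters} $1,\dots,n$. Let
$\Ic_\wb\subset\Lc$ be the family of products of the $\pi_\alpha$ in this order,
embedded by means of $N$. Let $\lambda_\wb$ be the product of the
$\lambda(\pi_\alpha,\pi_\beta)$ with $\alpha$ before $\beta$. The summands of
\eqref{eq:Phi} are sections of the sheaves $\lambda_\wb\Ic_\wb$. By (L3), their
poles contain no component of $D$ or $D'$.

Such a summand vanishes on $D$ unless 2 precedes 1 in $\wb$, so suppose that it
does. Generically on $D$, all interchanges other than that of 1 and 2 are
invertible. The interchange of 2 and 1 has image $\Sp(\pi_1,\pi_2)$, which gives
(S). Moreover, the letter 3 precedes 1 or follows 2. So $\lambda_\wb$ contains
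$\lambda(\pi_3,\pi_1)$ or $\lambda(\pi_2,\pi_3)$, and (L2) gives (W). Thus
$\Phi(\Hb_n)\subset\Sh_n$.

\subsection{Multisegments.}
To prove equality, fix $U$ and a point $d=u_1+\dots+u_n$ of $\Sym^n(\Sigma)$. By
faithful flatness it is enough to compare analytic stalks at $d$. Use the
coordinates $\pi_\alpha=u_\alpha\nu^{x_\alpha}$, and let $W\subset S_n$ be the
stabilizer of $(u_1,\dots,u_n)$. From now on sections are germs at $x=0$. The
stalk $\Sh_d$ consists of the $W$-invariant germs which satisfy (S) and (W) for
all choices of letters. The stalk of $\Phi(\Hb_n)$ is spanned by the germs
\begin{equation}\label{eq:germ}
\sum_{w\in W}w(\lambda_\wb\phi),\qquad\phi\in\Ic_\wb.
\end{equation}

A {\em multisegment} $\men$ is a partition of the letters into subsets
$\Delta_1,\dots,\Delta_k$, on each of which the $u_\alpha$ form a segment. Write
$a_j=a(\Delta_j)$ and $b_j=b(\Delta_j)$. We number the segments so that
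$b_1\leqslant\dots\leqslant b_k$, with longer segments first in case of a tie. A
{\em link} is a pair $(\alpha,\beta)$ in one segment with $u_\beta=u_\alpha\nu$.
Put $\|\men\|=\sum|\Delta_j|^2$. Let $Z_\men$ be the subspace on which all
$x_\alpha$, $\alpha\in\Delta_j$, have a common value $y_j$. Let $W_\men\subset W$
be the stabilizer of $\men$. The word $\wb(\men)$ lists
$\Delta_1,\dots,\Delta_k$ in turn, each in the order of decreasing $e$.

A {\em line} is a subset $u\nu^\ZZ$ of $\Sigma$. Two segments on the same line
are {\em linked} if their union is a segment longer than both. For $i<j$ put
$k_{ij}=1$ if $\Delta_i$ and $\Delta_j$ are linked, and otherwise
$$k_{ij}=\sum_{\gamma\in\Delta_i,\ \alpha\in\Delta_j}z(u_\gamma,u_\alpha).$$
By (L3) this sum is zero for segments on the same line. Set
$p_\men=\prod_{i<j}(y_i-y_j)^{k_{ij}}$.

\begin{lemma}\label{lem:bundle}
The image $\Sc_\men$ of $\Ic_{\wb(\men)}$ in $\Lc|_{Z_\men}$ is a subbundle. It
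contains $F|_{Z_\men}$ for every $F\in\Sh_d$.
\end{lemma}

\begin{proof}
By (N1), the map from any $\Ic_\wb$ to $\Lc$ is a composite of regular
interchanges which sort the word, in any way we like. Sorting each segment first,
we see from (N2) that $\Sc_\men$ is the image of the bundle with fiber
$\Sp(\Delta_1)\nu^{y_1}\times\cdots\times\Sp(\Delta_k)\nu^{y_k}$. We show that the
map of fibers at the origin,
\begin{equation}\label{eq:fiber}
\Sp(\Delta_1)\times\cdots\times\Sp(\Delta_k)\longrightarrow\Lc_0,
\end{equation}
is injective whenever $b_1\leqslant\dots\leqslant b_k$.

For any order of the segments, the operator in (N2) factors through this map. So
if two segments are not related by $\ll$, Proposition \ref{prop:irr} shows that
their product, in either order, maps isomorphically onto the image of that
operator for their letters. Since induction is exact, such a pair of neighbours in
\eqref{eq:fiber} may be interchanged without affecting injectivity.

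Let $j$ be the first index with $a_j$ minimal, and write $\Delta_j=(u,\Delta')$.
For $i<j$ we have $a_i>a_j$ and $b_i\leqslant b_j$. Hence $\Delta_i$ is not
related by $\ll$ to either $\Delta_j$ or $\Delta'$. Move $\Delta_j$ to the front,
embed $\Sp(\Delta_j)$ in $u\times\Sp(\Delta')$, and move $\Delta'$ back. As $e(u)$
is minimal, $\Lc_0$ is the product of $u$ with the corresponding fiber for the
other letters. Injectivity follows by induction on $n$.

Since $\Sc_\men$ is a subbundle, the second claim may be checked at the points of
$Z_\men$ near the origin where the $y_j$ are distinct. There, at level $U$, the
interchanges of letters from different segments are invertible. So $\Lc=\Ic_\wb$
nearby, where $\wb$ lists the segments in turn, each in increasing order. Let
$(\alpha,\beta)$ be a link. Moving another letter past the pair $\alpha\beta$
respects the submodule $\Sp(\pi_\alpha,\pi_\beta)$. By (S) and continuity, the
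value of $F$ therefore lies in $\cdots\times\Sp(\pi_\alpha,\pi_\beta)\times\cdots$.
Now apply Proposition \ref{prop:inter} to each segment.
\end{proof}

\begin{lemma}\label{lem:div}
If $F\in\Sh_d$ vanishes on $Z_{\men'}$ whenever $\|\men'\|>\|\men\|$, then
$F|_{Z_\men}$ is divisible by $p_\men$.
\end{lemma}

\begin{proof}
We may treat each pair $i<j$ separately. If the two segments are linked, replace
them by their union and intersection. This increases $\|\men\|$, and the new
subspace contains the hyperplane $y_i=y_j$ of $Z_\men$. So $F$ vanishes there.

Otherwise, first restrict $F$ by setting only the variables of $\Delta_j$ equal to
$y_j$. For $\gamma\in\Delta_i$ there is at most one $\alpha\in\Delta_j$ with
$z(u_\gamma,u_\alpha)>0$. It satisfies $e(u_\alpha)<b_i\leqslant b_j$, so it
begins a link. By (W) the restriction is divisible by
$(x_\gamma-y_j)^{z(u_\gamma,u_\alpha)}$. These factors are coprime for different
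$\gamma$, so their product divides it. Now restrict to $Z_\men$.
\end{proof}

\begin{lemma}\label{lem:tri}
(a) On $Z_\men$, the function $\lambda_{\wb(\men)}$ is nonzero and
$p_\men/\lambda_{\wb(\men)}$ is regular.

(b) It vanishes on $Z_{\men'}$ if $\men'\neq\men$ and
$\|\men'\|\geqslant\|\men\|$.
\end{lemma}

\begin{proof}
No pole of $\lambda_{\wb(\men)}$ contains a subspace $Z_{\men'}$, because the
members of a segment are distinct.

(a) The factors within one segment are units. The factors between $\Delta_i$ and
$\Delta_j$, $i<j$, give a unit times a power of $y_i-y_j$. For different lines the
exponent is $k_{ij}$. For the same line it is
$$\#\{u\in\Delta_i:u\nu\in\Delta_j\}-\#\{u\in\Delta_i:u\in\Delta_j\}
=[\,a_i\leqslant a_j-1\leqslant b_i\,]-[\,b_i=b_j\,],$$
where a bracket is 1 if its condition holds and 0 otherwise. With our numbering
this is $1$ for linked segments, $-1$ for identical segments, and $0$ in all other
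cases.

(b) Suppose that the function does not vanish on $Z_{\men'}$. Then $\beta$
precedes $\alpha$ in $\wb(\men)$ for each link $(\alpha,\beta)$ of $\men'$. Let
$b(\alpha)$ and $b'(\alpha)$ be the ends of the segments of $\men$ and $\men'$
which contain $\alpha$. The top letter $\beta$ of the latter does not come after
$\alpha$, so
$$b'(\alpha)=e(u_\beta)\leqslant b(\beta)\leqslant b(\alpha).$$
Since $\|\men\|=\sum_\alpha(2b(\alpha)-2e(u_\alpha)+1)$, the hypothesis forces
$b'=b$. So the same letters begin a link in $\men$ and in $\men'$, and each link of
$\men'$ stays within a group of segments of $\men$ having the same top element.

In such a group the lengths decrease. A given $u$ below the top therefore occurs
in the first $s$ segments, for some $s$. Its occurrence in the $l$th segment is
joined in $\men'$ to the occurrence of $u\nu$ in the $l'$th, with $l'\leqslant l$.
The map $l\mapsto l'$ is injective, hence the identity. Thus $\men'=\men$.
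\end{proof}

\subsection{End of the proof.}
Let $F\in\Sh_d$ vanish on every $Z_{\men'}$ with $\|\men'\|>l$, and let
$\|\men\|=l$. By Lemmas \ref{lem:bundle}, \ref{lem:div} and \ref{lem:tri}(a), the
restriction of $F/(|W_\men|\lambda_{\wb(\men)})$ to $Z_\men$ is a regular section
of $\Sc_\men$. Lift it to $\phi\in\Ic_{\wb(\men)}$ and form the germ
\eqref{eq:germ}. By Lemma \ref{lem:tri}(b), this germ agrees with $F$ on $Z_\men$.
It vanishes on $Z_{\men'}$ if $\|\men'\|\geqslant l$ and $\men'\notin W\men$.

Subtracting one such germ for each $W$-orbit, we make $F$ vanish on every
$Z_{\men'}$ with $\|\men'\|\geqslant l$. Now use descending induction on $l$. At
$l=n$ all segments have length 1 and $Z_\men$ is the whole space, so $F$ has
become zero. This proves Theorem \ref{thm:main}.

\section{Local cohomology and the proofs of Theorems \ref{thm:duality} and
\ref{thm:cubic}.}

\subsection{Duality.}
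Fix $r$ and $U$. Let $A$ be the tensor product of the spherical Hecke algebras at
a finite nonempty set of places outside $\den$. It acts on $B$ through the Satake
map, which sends the finitely many relevant components of
$\coprod_n\Sym^n(\Sigma)$ to $\Spec A$. This map is finite, because the coordinates
on $\Sigma^n$ and their inverses are integral over $A$. The Satake parameters at
all places outside $\den$ separate points \cite[Theorem 4.2]{JS}. By
noetherianity, finitely many places already do so, and we choose $A$ accordingly.
Let $\aen\subset A$ be the maximal ideal of $d^\vee$. Local cohomology at $d^\vee$
is then local cohomology at $\aen$.

We compute $R\Gamma_\aen(C)$ in two ways. If $M$ is a finitely generated
$A$-module, the linear dual of a resolution of $M$ by free modules of finite rank
is an injective resolution of $M^*$. The functor $M\mapsto\Gamma_\aen(M^*)$ is
Matlis duality, which is exact. Hence $R\Gamma_\aen(M^*)=\Gamma_\aen(M^*)$. The
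pairing of $C$ with $B$ transposes Hecke operators, and this exchanges $d$ and
$d^\vee$. Therefore $H^iR\Gamma_\aen(C)$ is the Matlis dual of $\Tb^U_{i,n}$ at
$d$.

On the other hand, Lemma \ref{lem:trunc} allows us to replace $C$ by $C^b$. For
proper $P$, an element of $\aen$ acts bijectively on $C_P^b$ by Lemma
\ref{lem:invert}, so $R\Gamma_\aen(C_P^b)=0$. What remains is
$R\Gamma_\aen(C^b_{GL_r})[-1]$. Let $C^+$ and $C^-$ consist of the functions in
$C^b_{GL_r}$ on whose support the degree is bounded below and above, respectively.
There are only finitely many bundles with given degree and bounded polygon, so the
sequence
$$0\to(\Hb^{(r)})^U\to C^+\oplus C^-\to C^b_{GL_r}\to0$$
is exact. The ideal $\aen$ contains $T_{x,r}-c$ for some $c\neq0$. As $T_{x,r}$ is
invertible and shifts the degree, a geometric series inverts this element on each
of $C^+$ and $C^-$. Thus $R\Gamma_\aen(C)\simeq R\Gamma_\aen((\Hb^{(r)})^U)$, which
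proves Theorem \ref{thm:duality}.

\subsection{Relations.}
Put $J_n=\ker\mu_n$. The definition of the bar complex gives
$$\Tb_{2,n}=J_n/(\Hb_1\times J_{n-1}+J_{n-1}\times\Hb_1).$$
Let $n\geqslant3$, fix $U$, and put
$Q=\Gamma_\qcom(\Sigma^n,\Lc)^{S_n}/\Sh_n$. The first module in this quotient is
locally free on $\Sym^n(\Sigma)$, so Theorem \ref{thm:main} gives
$H^2_d(\Hb_n^U)=H^1_d(Q)$. By local duality, this group is nonzero exactly on the
support of $\mathcal{E}xt^{n-1}(Q,\Oc)$. That support has dimension at most 1 and is
stable under simultaneous twists, so it is a union of curves. A curve belongs to
it if and only if its generic point is associated to $Q$.

By the definition of $\Sh_n$, the module $Q$ embeds in the direct sum of a torsion
free module on $D$ and of the sections of $\Lc|_{D'}$. Its associated points
therefore have dimension $n-1$ or $n-2$, and those of dimension $n-2$ come from
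$D'$. For $n\geqslant4$ none is a curve. So $\Tb_{2,n}=0$ by Theorem
\ref{thm:duality}.

For $n=3$ only the curves formed by the points $\pi+\pi\nu+\pi'$ with
$\Lambda(\pi',\pi)=0$ can occur. At such a point $W$ is trivial and there is just
one possible link. For $U$ small, Lemma \ref{lem:bundle} gives a germ which
satisfies (S) and does not vanish at the point. Its class in $Q$ is nonzero and
supported on the curve, so the curve is associated. Finally, (L2) shows that this
set of points is stable under $d\mapsto d^\vee$. This proves Theorem
\ref{thm:cubic}.

\section{Commuting varieties and the proof of Theorem \ref{thm:syz}.}

\subsection{The wheel ideal.}
Let $U=GL_r(\widehat\Oc)$, let the $u_\alpha$ be unramified, and keep the notation
of Section \ref{sec:special}. The group $W$ acts trivially on the fiber of the line
bundle $\Lc$ at the origin, so $\Lc$ has an invariant local generator. By Theorem
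\ref{thm:main}, the analytic stalk of $H$ at $d$ is then generated by the
following homogeneous ideal $I$ of $R=\CC[x_1,\dots,x_n]^W$. A polynomial $F$ lies
in $I$ if, whenever $u_\beta=u_\alpha\nu$, its restriction to $x_\beta=x_\alpha$ is
divisible by
\begin{equation}\label{eq:wheel}
\prod_\gamma(x_\gamma-x_\alpha)^{z(u_\gamma,u_\alpha)}.
\end{equation}
The local cohomology of $I$ vanishes above degree $n$, and its first nonzero group
has degree $\depth I$. So Theorem \ref{thm:syz} follows from Theorem
\ref{thm:duality} and the next statement.

\begin{prop}\label{prop:depth}
(a) The number $k=\depth I$ satisfies $k(k+1)/2\geqslant n$.

(b) If $g\geqslant1$ and $n=i(i+1)/2$, there is a point $d$, formed by characters
$\nu^s$ of $G_1$, for which $\depth I=i$.
\end{prop}

\subsection{The wheel ideal as equivariant homology.}
Join two lines $\ell,\ell'$ by $z(u,u')$ edges, where $u\in\ell$, $u'\in\ell'$ and
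$e(u)=e(u')+\half$. By (L2) this number depends only on the unordered pair of
lines. Orient the edges in any way. Let $V$ have a basis $v_\alpha$ indexed by the
letters, and let $V_u$ be spanned by the $v_\alpha$ with $u_\alpha=u$. Put
$$G=\prod_uGL(V_u),\quad E=\bigoplus_u\Hom(V_u,V_{u\nu}),\quad
E'=\bigoplus_{\ell\to\ell'}\ \bigoplus_{u\in\ell}\Hom(V_u,V_{u'}),$$
where $u'\in\ell'$ is determined by $e(u')=e(u)-\half$. Let
$Y\subset E\times E'$ be the variety of pairs $(\omega,\theta)$ such that the
component of $\theta$ along each arrow commutes with $\omega$. We write $H^G_*$ for
equivariant Borel--Moore homology with complex coefficients. It is a module over
$H^*_G(\mathrm{pt})=R$.

For a multisegment $\men$, let $\omega_\men$ send $v_\alpha$ to $v_\beta$ for each
link $(\alpha,\beta)$ and kill the other basis vectors. These elements represent
the $G$-orbits in $E$, one for each $W$-orbit of multisegments. The equivariant
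cohomology of the orbit is $\CC[y]^{W_\men}$, and restriction to the orbit is
restriction of polynomials to $Z_\men$.

Attach to a segment the interval
$J(\Delta)=[a(\Delta)-\half,\,b(\Delta)+\half]$, of length $|\Delta|$. Say that
$\Delta'$ {\em enters} $\Delta$ if $J(\Delta')$ begins before $J(\Delta)$ and ends
in its interior. Each segment spans a cyclic $\CC[\omega_\men]$-module. By looking
at the image of its generator, we get the following.
\begin{itemize}
\item[$(*)$] The fiber $E'_\men$ of $Y$ over $\omega_\men$ has a weight basis
indexed by the triples consisting of an arrow $\ell\to\ell'$, a segment $\Delta$ on
$\ell$, and a segment $\Delta'$ on $\ell'$ which enters $\Delta$.
\end{itemize}

\begin{lemma}\label{lem:BM}
The direct image $H^G_*(Y)\to H^G_*(E\times E')=R$ is an isomorphism onto $I$.
\end{lemma}

\begin{proof}
The part $Y_\men$ of $Y$ over the orbit of $\omega_\men$ is a vector bundle over
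this orbit. We claim that the Euler class of its normal bundle in $E\times E'$ is
$\pm p_\men$. The normal space to the orbit is the group $\Ext^1$ of
$(V,\omega_\men)$ with itself. It has one weight $\pm(y_i-y_j)$ for each linked
pair.

Now take an edge between the lines of $\Delta_i$ and $\Delta_j$, with $i<j$, so
that $b_i<b_j$. Let $c$ be the number of $\gamma\in\Delta_i$ with
$e(u_\gamma)>a_j$. If the edge points towards $\Delta_j$, the corresponding part
of $E'$ has dimension $c$, and $\Delta_j$ does not enter $\Delta_i$. If it points
towards $\Delta_i$, the dimension is $c+1$ when $\Delta_i$ enters $\Delta_j$, and
$c$ otherwise. In all cases the edge contributes $c$ weights $\pm(y_i-y_j)$ to
$E'/E'_\men$. Summing over the edges gives $k_{ij}$, as claimed.

A class supported on $Y$ restricts on $\{\omega_\men\}\times E'$ to a multiple of
the Euler class of $E'/E'_\men$. If $\men$ has a single link, this Euler class is
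\eqref{eq:wheel} up to sign. So the image lies in $I$.

We have $\|\men\|=n+2\sum_{l\geqslant1}\rk\omega_\men^l$. Thus the sets
$\|\men\|\leqslant l$ are closed in $E$, and each orbit is open and closed in its
layer. The homology of each $Y_\men$ is even, so the long exact sequences break up,
as in \cite{AB}. This filters $H^G_*(Y)$ with graded pieces $\CC[y]^{W_\men}$. The
$l$th step maps to polynomials vanishing on all $Z_{\men'}$ with $\|\men'\|>l$. On
the piece of $\men$, direct image followed by restriction to $Z_\men$ is
multiplication by $\pm p_\men$. This gives injectivity. Surjectivity follows from
Lemma \ref{lem:div} by descending induction on $l$.
\end{proof}

\subsection{A coarser stratification.}
The piece of $\men$ in this filtration has depth equal to the number of segments,
which can be small. We improve the estimate by merging orbits.

Call a link from exponent $t$ to $t+1$ in a segment $\Delta$ {\em covered} if some
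segment that starts later than $\Delta$ contains a letter of exponent $t+\half$.
Given $\men$, go through the values of $t$ in increasing order, and cut all links
from $t$ to $t+1$ which are not covered in the current multisegment. Call the
result $\ren$ the {\em reduction} of $\men$. Cuts from time $t$ on do not change
where the segment of a letter of exponent at most $t+\half$ starts. Hence all links
of $\ren$ are covered.

\begin{lemma}\label{lem:count}
If $\ren$ has $k$ segments, then $n\leqslant k(k+1)/2$. Moreover,
$\dim E'_\men=\dim E'_\ren$.
\end{lemma}

\begin{proof}
List the intervals of $\ren$ as $J_1,\dots,J_k$, in the order of decreasing starts.
Each link $[t,t+1]$ of the $j$th segment lies in some $J_l$ with $l<j$. So $J_j$
adds at most 1 to the measure of $J_1\cup\dots\cup J_{j-1}$. Its length is
therefore at most $j$, which gives the first claim.

Next, suppose that cutting an uncovered link splits $\Delta$ into a lower part
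$\Delta^-$ and an upper part $\Delta^+$, at the point $p=t+\half$. Let $\Delta'$ lie
on an adjacent line. If $p\notin J(\Delta')$, then $J(\Delta')$ meets at most one of
the two new intervals, and it is placed with respect to that one as it was with
respect to $J(\Delta)$. If $p\in J(\Delta')$, then $\Delta'$ starts before
$\Delta$. In this case $J(\Delta^-)\subset J(\Delta')$, and $\Delta'$ enters
$\Delta^+$ if and only if it enters $\Delta$. None of $\Delta,\Delta^\pm$ enters
$\Delta'$. So the number of triples in $(*)$ is unchanged.
\end{proof}

\begin{lemma}\label{lem:cells}
Let $E_\ren$ be the union of the orbits whose reduction is $W$-conjugate to $\ren$.
These sets are the layers of a filtration of $E$ by closed subsets. Each is an
equivariant affine bundle over a homogeneous space $G/S$, where $S$ is connected
and its rank is at least the number of segments of $\ren$.
\end{lemma}

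\begin{proof}
We describe the reduction without a basis. For $\omega\in E$ define subspaces
$V_u^{\leqslant a}$ and $O_u$ of $V_u$, by recursion on $t=e(u)$:
$$V_u^{\leqslant a}=\begin{cases}V_u,&a\geqslant t,\\
\omega\bigl(V_{u\nu^{-1}}^{\leqslant a}\cap O_{u\nu^{-1}}\bigr),&a<t,\end{cases}
\qquad O_u=V_u^{\leqslant s(t)}.$$
Here $s(t)$ is the least $a$ such that $V_{u'}^{\leqslant a}=V_{u'}$ for all $u'$ of
exponent $t+\half$. It is $-\infty$, and $O_u=0$, if there is no letter of that
exponent.

Take $\omega=\omega_\men$. By induction on $t$, the space $V_u^{\leqslant a}$ is
spanned by the basis vectors whose segment in $\ren$ starts at or before $a$. The
links that survive are those beginning in $O=\bigoplus O_u$. So the numbers
$\dim V_u^{\leqslant a}$ and the $W$-orbit of $\ren$ determine each other. They also
determine the triple $(V,O,\omega|_O)$ up to isomorphism.

List these numbers in the order of increasing $e(u)$. On the locus where the
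earlier ones are fixed, the next is the rank of a map of vector bundles. The
lexicographic order therefore gives the required filtration, and
$\omega\mapsto(O,\omega|_O)$ is a morphism from $E_\ren$ onto a single orbit $G/S$.
The recursion uses only $\omega|_O$. Hence the fiber of this morphism is the affine
space of all extensions of $\omega|_O$ to $V$.

The group $S$ is the unit group of the endomorphism algebra of the triple, so it is
connected. It contains the torus which rescales the segments of $\ren$
independently.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:depth}(a)]
By Lemma \ref{lem:count}, the part of $Y$ over $E_\ren$ is a vector bundle. By Lemma
\ref{lem:cells}, its equivariant homology is an even shift of $H^*(BS)$. This is a
polynomial ring in $\rk S$ variables, finite over $R$, so it has depth $\rk S$. By
evenness, $I=H^G_*(Y)$ is filtered by these modules. Thus $\depth I$ is at least the
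least number of segments of a reduction, and Lemma \ref{lem:count} applies.
\end{proof}

\subsection{The staircase.}\label{sec:stair}
It remains to prove Proposition \ref{prop:depth}(b). Write the numerator of the zeta
function of $X$ as $\prod_{c=1}^g(1-\sigma_ct)(1-qt/\sigma_c)$, and identify the
character $\nu^s$ with $q^s\in\CC^*$. The lines are the cosets of $q^\ZZ$, and we may
take the arrows to be $\sigma_c\ell\to\ell$ for $c=1,\dots,g$. Let $d$ be the sum of
the segments
$$\Delta_j=\{\sigma_1^jq^{-l}:0\leqslant l<j\},\qquad j=1,\dots,i.$$
Their intervals $J(\Delta_j)=[\frac{1-j}2,\frac{1+j}2]$ are nested. Their lines may
coincide, or be joined by extra arrows. We remove these coincidences by
localization.

Let $T\subset G$ be the diagonal torus. Let an extra group $\CC^*$ act on $E'$, with
weight 1 on the arrows with $c=1$ and weight $i$ on the others. Put
$M=H_*^{T\times\CC^*}(Y)$. The stratification by the $Y_\men$ shows that $M$ is even.
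So the extra equivariant parameter is a nonzerodivisor on $M$, with quotient
$H^T_*(Y)=I\otimes_R\CC[x]$. Therefore $M$ and $I$ have the same projective
dimension.

Let $T'\subset T\times\CC^*$ be the one-parameter subgroup which has weight $j$ on
the letters of $\Delta_j$ and projects identically to $\CC^*$. Its fixed locus
$Y_0\subset Y$ consists of the commuting pairs in which $\omega$ preserves the span
of each $\Delta_j$, and $\theta$ has only components from $\Delta_j$ to
$\Delta_{j-1}$, along the arrows with $c=1$. By the localization theorem, $M$ agrees
with $H_*^{T\times\CC^*}(Y_0)=H_*^T(Y_0)\otimes H^*(BT')$ at the generic point of the
Lie algebra of $T'$. Hence $\pd I\geqslant\pd H_*^T(Y_0)$. By the
Auslander--Buchsbaum formula,
$$\depth I\leqslant\depth H_*^T(Y_0).$$

Stratify $Y_0$ according to which links of the $\Delta_j$ are cut, that is, have
coefficient zero in $\omega$. A stratum with $k$ pieces is a vector bundle, of some
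rank $h$, over a $T$-orbit of dimension $n-k$. Put $H^T_{2l}$ in degree $-l$. The
stratum contributes to $H_*^T(Y_0)$ a graded piece $\CC[y_1,\dots,y_k]$, generated in
degree $-(n-k+h)$. The only local cohomology group of this piece is $H^k$, and its
top degree is $-n-h$.

We compute $h$ by $(*)$. If nothing is cut, then $k=i$, and $h=0$ because the
intervals are nested. Otherwise let $\Delta_j$ be the shortest segment that is cut.
Then $\Delta_{j-1}$ is whole and enters the top piece of $\Delta_j$, so $h>0$. In
degree $-n$, therefore, only the uncut stratum contributes to local cohomology, and
it does so in $H^i$. This shows that $\depth I\leqslant i$, and part (a) gives
equality. Proposition \ref{prop:depth} and Theorem \ref{thm:syz} follow.

\end{document}
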